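\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\del{\partial}
\newcommand\W{\mathcal{W}}
\newcommand\X{\mathcal{X}}
\newcommand\HH{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title[Unique tangent maps mod $p$]{Area minimising hypersurfaces mod $p$ have unique tangent maps in dimension three and at frequency two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a three-dimensional area minimising hypersurface mod $p$ has a unique tangent map at every flat singular point. In all dimensions we prove the same at every flat singular point of planar frequency two, so that every flat singular point has a unique second order blow-up. No assumption is made on the classical singularities. Uniqueness at all flat singular points was previously known only for surfaces, for $p=4$, and when the classical singularities of the support are immersed.

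Both results come from a {\L}ojasiewicz inequality for harmonic maps into a singular cone. The energy is not analytic, since nodal domains of a tangent map can merge under perturbation. In dimension three we construct the required variation from a derivation on a field of Hahn series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Main Results}

An area minimising hypersurface with integer coefficients is smooth wherever it has a planar tangent cone. This fails for coefficients in $\mathbb Z_p$ when $p=2Q\geq4$ is even. Singular points with a planar tangent cone are called \emph{flat}. They have density $Q$ and a unique tangent plane \cite{MW24}, and in an $n$-dimensional hypersurface they form a countably $(n-2)$-rectifiable set \cite{DLHMSS22,Sko23}.

The tangent plane does not record how the sheets meet. Near a flat singular point, placed at $0$, the hypersurface is the union of the graphs of Lipschitz functions $u_1\leq\dots\leq u_Q$ over the tangent plane. Write
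$$u=(u_1,\dots,u_Q),\qquad \|u\|_r^2:=r^{-n}\int_{B_r}|u|^2 .$$
A \emph{tangent map} is a limit of $u(r_j\,\cdot)/\|u\|_{r_j}$ for some $r_j\downarrow0$. All tangent maps are homogeneous of the same integer degree $d\geq2$, the \emph{planar frequency}.

Minter and Stanbury \cite{MS26} showed that when the classical singularities of the support are immersed, the support near $0$ is a union of smooth minimal graphs. Uniqueness of the tangent map then follows from Taylor's theorem. For $p=4$ this structure is due to White \cite{Whi79}. Question 3 of \cite{MS26} asks whether tangent maps are unique in general. The case $n=2$ was settled by Skorobogatova, Spolaor and Stuvard \cite{SSS25}, and we assume $n\geq3$ throughout.

Let $\HH_d$ be the space of homogeneous harmonic polynomials of degree $d$ on $\R^n$, and let
$$\W:=\Big\{a\in\R^Q: a_1\leq\dots\leq a_Q,\ \sum a_i=0\Big\}.$$

\begin{theorem}\label{thm:main}
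Let $T^n$ be an area minimising hypersurface mod $p$ in an open subset of $\R^{n+1}$, with $\del^pT=0$. Let $0$ be a flat singular point of planar frequency $d$. Suppose that $n=3$ or $d=2$. Then $T$ has a unique tangent map at $0$.

More precisely, there are $\beta,C>0$, polynomials $\varphi,q\in\HH_d$, not both zero, and a unit vector $c(\Omega)\in\W$ for each component $\Omega$ of $\{q\neq0\}$, such that for all small $x\neq0$,
\begin{equation}\label{eq:expansion}
\Big|u_i(x)-\varphi(x)-c_i(\Omega)|q(x)|\Big|\leq C|x|^d\,\big|\log|x|\big|^{-\beta}.
\end{equation}
Here $\Omega$ is the component containing $x$, and the third term is omitted if $q(x)=0$.
\end{theorem}

Thus in $\R^4$ the tangent map is unique at every flat singular point. In higher dimensions we still obtain a statement at every such point.

\begin{corollary}\label{cor:second}
In every dimension, $r^{-2}u(r\,\cdot)$ converges locally uniformly as $r\downarrow0$ at every flat singular point. The limit is non-zero exactly when the planar frequency is $2$.
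\end{corollary}

\begin{remark}
This does not settle \cite[Question 3]{MS26} in full. The case in which both $n\geq4$ and $d\geq3$ remains open. Also, the question is posed there for a class of stable varifolds, whereas we use the minimising property, in Lemma \ref{lem:approx}.
\end{remark}

\textbf{Overview of the Proof.} For $n=2$, the nodal domains of $q$ in \eqref{eq:expansion} are sectors, and they keep their shape as $q$ varies. For $n\geq3$ they need not. Take $q=x_1x_2$ in $\R^3$, with different vectors $c(\Omega)$ on the two quadrants where $q>0$. Adding a small positive multiple of $2x_3^2-x_1^2-x_2^2$ joins these quadrants by a thin neck, across which $c$ cannot jump. So this perturbation is not integrable, and it costs energy on one side only. This obstructs both an integrability argument and the analytic reduction of Simon \cite{Sim83}.

We nevertheless prove a {\L}ojasiewicz inequality for the linearised problem (Theorem \ref{thm:loj}). Suppose it fails. We first show that the non-linear part of the equation is negligible away from the necks. We then find a small $\xi\in\HH_d$ which, up to a deformation of the domain, rescales every neck at once. The inner and outer variation formulae show that moving $q$ along $\xi$ changes the energy at a rate comparable to the energy. This is impossible, because $\xi$ is small.

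For $d=2$, we read off $\xi$ from the small eigenvalues of $q$. For $n=3$, the necks can cluster at many scales. There we regard the coefficients of $q$, and the positions of the necks, as generalised power series in the energy, and we differentiate them. This plays the part of the curve selection lemma in the usual proofs of {\L}ojasiewicz inequalities (cf.~\cite{Kur98}).

We use a monotonicity formula of the type introduced by Weiss \cite{Wei99}. The passage from a {\L}ojasiewicz inequality to uniqueness follows \cite{Sim83}. Logarithmic rates caused by one-sided perturbations are familiar from the obstacle problem \cite{CSV18}.

\textbf{Structure of the Paper.} The rest of this section lists the results we use and states Theorem \ref{thm:loj}, which is proved in Section \ref{sec:loj}. Section \ref{sec:unique} deduces Theorem \ref{thm:main} and Corollary \ref{cor:second}. Section \ref{sec:open} lists open questions.

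\subsection{Background}

Let $\X$ consist of two copies $\W_\pm$ of $\W$ glued at $0$, with the path metric. This is a locally compact CAT(0) cone. For a map $v$ into $\X$ we write
$$\rho:=\pm|v|\ \text{ where }v\in\W_\pm,\qquad e:=v/|v|\in\W\ \text{ where }\rho\neq0 .$$
A map is \emph{harmonic} if it minimises the Dirichlet energy for its boundary values. We use three facts about flat singular points.

\begin{enumerate}[label=(\Alph*)]
\item The sheets satisfy $\sup_{B_r}|\nabla u|\leq Cr^{-1}\|u\|_{2r}$ for small $r$ \cite[Theorem A]{MW24}. On each component of $\{u_1<u_Q\}$ they are smooth, and are all oriented upwards or all downwards (see \cite[Sections 1.1 and 2.1]{MS26}). Recording this sign, we regard $u$ as a Lipschitz map into $\R\times\X$, whose components are the average and the average-free part of the sheets.

This target is the space of special $Q$-points of \cite{DLHMS22}, with its length metric. By \cite{DLHMS22}, any Lipschitz map into it has a graph which is a current mod $p$. The boundary of the graph is determined by the trace, and its mass is at most $\sum_i\int(1+|\nabla u_i|^2)^{1/2}$.

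\item There is a finite $d>1$ such that every sequence $r_j\downarrow0$ has a subsequence giving a non-zero tangent map, homogeneous of degree $d$. In particular $\|u\|_{2r}/\|u\|_r\to2^d$ \cite[Section 3]{KMW}.

\item If $v:\R^n\to\X$ is harmonic, non-zero and homogeneous, then $\rho$ is a harmonic polynomial and $e$ is constant on each component of $\{\rho\neq0\}$ \cite[Section 3]{DLHMSS22}.
\end{enumerate}

We also use the standard theory of harmonic maps into CAT(0) spaces \cite{GS92,KS93}. The Dirichlet problem is solvable, and if $h$ is harmonic and has the same trace as $u$, then
\begin{equation}\label{eq:convex}
\int|\nabla\dist(u,h)|^2\leq2\int\big(|\nabla u|^2-|\nabla h|^2\big).
\end{equation}
A convex function of a harmonic map is subharmonic, and so is the distance between two harmonic maps. Harmonic maps obey interior Lipschitz estimates, and their locally uniform limits are harmonic. Since $\W$ is convex, a harmonic map into $\X$ is an $\R^Q$-valued harmonic function on $\{\rho\neq0\}$.

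\subsection{Main Result for Harmonic Maps}

For a fixed integer $d\geq 2$ we write $\dot f:=x\cdot\nabla f-d f$. For a map into $\X$ this is computed in $\W_\pm$, and is zero where $v=0$. Note that $v\cdot\dot v=\rho\dot\rho$ and $|\dot\rho|\leq|\dot v|$.

\begin{theorem}\label{thm:loj}
Suppose $n=3$ or $d=2$. There are $\gamma\in(0,1)$ and $C$, depending only on $n,d,Q$, such that every harmonic map $v:B_1\to\X$ satisfies
$$\Big|\int_{B_1}v\cdot\dot v\Big|\leq C\,\|v\|_{L^2(B_1)}^{1-\gamma}\,\|\dot v\|_{L^2(B_1)}^{1+\gamma}.$$
\end{theorem}

\section{Proof of Theorem \ref{thm:loj} ({\L}ojasiewicz Inequality)}\label{sec:loj}

We rescale so that $v$ is harmonic on $B_4$ with $\|v\|_{L^2(B_4)}=1$, and set $\sigma:=\|\dot v\|_{L^2(B_4)}$. Sections \ref{sec:id}--\ref{sec:tubes} hold for all $n\geq3$ and $d\geq2$.

\subsection{Variational Identities}\label{sec:id}

For Lipschitz $\phi$ and $X$ with compact support, outer and inner variations give
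\begin{equation}\label{eq:var}
\int\big(\phi|\nabla v|^2+\rho\nabla\rho\cdot\nabla\phi\big)=0,\qquad
\int\big(|\nabla v|^2\dv X-2\,\del_iv\cdot\del_kv\,\del_iX^k\big)=0 .
\end{equation}
These yield the Weiss formula
\begin{equation}\label{eq:weiss}
W(t):=t^{1-n-2d}\int_{\del B_t}v\cdot\dot v,\qquad W'(t)=2t^{-n-2d}\int_{\del B_t}|\dot v|^2 .
\end{equation}
Write $W:=W(1)$. Then $W(t)=W+O(\sigma^2)$ for $t\in[\frac12,4]$, and by Fubini's theorem
\begin{equation}\label{eq:W}
\int_{B_4}v\cdot\dot v=c(n,d)W+O(\sigma^2),\qquad c(n,d)>0 .
\end{equation}
For $t\in[\frac18,1]$ the map $t^{-d}v(t\,\cdot)$ is harmonic. Integrating its derivative in $t$, and then using subharmonicity of the distance, we get
\begin{equation}\label{eq:hom}
\big\|\dist(t^{-d}v(t\,\cdot),v)\big\|_{L^2(B_4)}+\sup_{B_3}\,\dist(t^{-d}v(t\,\cdot),v)\leq C\sigma .
\end{equation}

Let $q$ be the $L^2(B_4)$-projection of $\rho$ onto $\HH_d$, and define
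$$w:=\rho-q,\qquad S:=\nabla w\otimes\nabla w+\rho^2\,\nabla e\otimes\nabla e,\qquad \ell(\phi):=\int\nabla\rho\cdot\nabla\phi=\int\nabla w\cdot\nabla\phi .$$
Thus $S$ is a non-negative symmetric matrix, with $S_{ik}=\del_iw\,\del_kw+\rho^2\del_ie\cdot\del_ke$. We write $\|w\|:=\|w\|_{L^2(B_4)}$.

\begin{lemma}\label{lem:id}
Let $0\leq\chi\in C^\infty_c(B_4)$ be radial, non-zero, and constant on $B_{1/2}$. There is $c_\chi>0$ such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $|\ell(\chi\xi)|\leq C\sigma|\xi|$ for all $\xi\in\HH_d$;
\item $\ell(\chi q)=-c_\chi W+O(\sigma^2+\sigma\|w\|)$;
\item $\int\chi\tr S=c_\chi W+O(\sigma^2+\|w\|^2)$.
\end{enumerate}
Moreover, for every compactly supported Lipschitz vector field $X$,
\begin{equation}\label{eq:virial}
2\ell(\nabla q\cdot X)=\int\big(\tr S\,\dv X-2S:\nabla X\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\xi$ is harmonic and homogeneous,
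$$\ell(\chi\xi)=\int\nabla\chi\cdot(\xi\nabla\rho-\rho\nabla\xi)=\int\frac{\chi'}{|x|}\,\xi\dot\rho .$$
This gives (a). Taking $\xi=q=\rho-w$ gives (b), with $c_\chi:=-\int\chi'(t)t^{n+2d-2}\,dt>0$.

The first identity in \eqref{eq:var} says $\ell(\chi\rho)=-\int\chi\rho^2|\nabla e|^2$. Subtracting $\ell(\chi w)$ gives
$$\ell(\chi q)=-\int\chi\tr S-\int\frac{\chi'}{|x|}\,w\,(dw+\dot\rho),$$
and (c) follows.

Finally, substitute $\nabla v\otimes\nabla v=\nabla q\otimes\nabla q+\nabla q\otimes\nabla w+\nabla w\otimes\nabla q+S$ into the second identity in \eqref{eq:var}. As $q$ is harmonic, the first term contributes $0$ and the mixed terms contribute $-2\ell(\nabla q\cdot X)$.
\end{proof}

We also need to control $\Delta\rho$. For a unit vector $a\in\R^Q$, let
$$F_a^\pm:=|v|-a\cdot v=\tfrac12|\rho||e-a|^2\quad\text{on }\{\pm\rho>0\},\qquad F^\pm_a:=0\quad\text{elsewhere}.$$
Each of $F_a^\pm$, $\rho+F_a^-$ and $-\rho+F_a^+$ is a convex function of $v$. Indeed, each is convex on $\W_+$ and on $\W_-$, and its slope does not decrease when a geodesic passes through $0$. Hence $\Delta\rho$ is a Radon measure, and for all unit vectors $a,b$,
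\begin{equation}\label{eq:sandwich}
|\rho||\nabla e|^2\leq|\Delta\rho|\leq\Delta F_a^++\Delta F_b^- .
\end{equation}
The first inequality holds because $\Delta|v|=|v||\nabla e|^2$ on $\{\rho\neq0\}$.

\subsection{A Contradicting Sequence}\label{sec:seq}

Suppose Theorem \ref{thm:loj} fails. Then there are $v_j$ as above with
$$\Big|\int_{B_4}v_j\cdot\dot v_j\Big|>j\sigma_j^{1+1/j}.$$
We drop the index $j$. All limits are taken along a fixed non-principal ultrafilter, and all inequalities are meant to hold for a set of indices in it.

By Cauchy--Schwarz, $\sigma\to0$. By \eqref{eq:W}, $|W|=\sigma^{1+o(1)}$. By \eqref{eq:hom}, $v$ converges in $L^2(B_4)$ to a non-zero homogeneous harmonic map. So (C) gives $w\to0$ and $q\to q_0$, where $0\neq q_0\in\HH_d$.

\begin{lemma}\label{lem:w}
We have $W>0$ and $\|w\|^2=o(W)$.
\end{lemma}

\begin{proof}
Let $G:=|W|+\|w\|^2$, so that $\sigma^2=o(G)$. By Lemma \ref{lem:id}(c), $\int_{B_3}\tr S\leq CG$. Hence $w/\sqrt G$ converges weakly in $W^{1,2}(B_3)$. By \eqref{eq:hom} it converges strongly in $L^2(B_4)$, and the limit $w_0$ is homogeneous of degree $d$ and orthogonal to $\HH_d$.

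Let $\phi\in C_c^\infty(B_3\cap\{\nabla q_0\neq0\})$. Taking $X=\phi\nabla q/|\nabla q|^2$ in \eqref{eq:virial} gives $\ell(\phi)=O(G)$. So $w_0$ is harmonic away from $\{\nabla q_0=0\}$. This algebraic set has dimension at most $n-2$, hence zero capacity, and is therefore removable. Thus $w_0\in\HH_d$, and so $w_0=0$.

This proves $\|w\|^2=o(|W|)$. Lemma \ref{lem:id}(c) then gives $W>0$.
\end{proof}

Put $\eps:=W$. From now on $\chi$ is a fixed cut-off as in Lemma \ref{lem:id}, supported in $\{\frac34<|x|<\frac32\}$. We have shown
\begin{equation}\label{eq:summary}
\sigma\leq\eps^{1-o(1)},\qquad\|w\|^2=o(\eps),\qquad\int_{B_3}\tr S\leq C\eps,\qquad\ell(\chi q)=-(c_\chi+o(1))\eps .
\end{equation}
The contradiction will come from the following observation.

\begin{lemma}\label{lem:triple}
There are no constants $\lambda,\gamma>0$, polynomials $\xi\in\HH_d$ and Lipschitz vector fields $X$ satisfying
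\begin{equation}\label{eq:triple}
|\xi|\leq\eps^\gamma,\qquad\ell(\chi\nabla q\cdot X)\geq-o(\eps),\qquad\ell\big(\chi(\xi+\nabla q\cdot X-\lambda q)\big)=o(\eps).
\end{equation}
\end{lemma}

\begin{proof}
With \eqref{eq:summary}, the last two conditions give $\ell(\chi\xi)\leq-(\lambda c_\chi-o(1))\eps$. But Lemma \ref{lem:id}(a) gives $|\ell(\chi\xi)|\leq\eps^{1+\gamma-o(1)}$.
\end{proof}

\subsection{Estimates Away from the Necks}\label{sec:tubes}

Set $\delta:=|\log\eps|^{-2}$. Consider a ball $B_r(z)$ with $|z|=1$ and $\eps^2\leq r\leq\frac1{10}$, and let $m:=\sup_{B_r(z)}|q|$. We call the ball \emph{regular} if $|q-l|\leq\delta m$ on it for some affine function $l$. Its \emph{tube} is
$$\mathcal T:=\bigcup_{1/2\leq t\leq2}tB_{r/8}(z).$$

\begin{lemma}\label{lem:tube}
Fix $\kappa\in(0,1)$. If $B_r(z)$ is regular and $m^2r^{n-3}\geq\eps^{1-\kappa}$, then
$$m\,|\Delta\rho|(\mathcal T)\leq\eps^{1+\kappa/2-o(1)},$$
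where the term $o(1)$ does not depend on the ball.
\end{lemma}

\begin{proof}
Throughout, $t$ ranges over $[\frac12,2]$. Note that $\delta^{-C}=\eps^{-o(1)}$ and $m\geq\eps^{1/2}$.

\emph{Step 1: $\rho$ is close to $l$.} By \eqref{eq:summary}, there is a sphere of radius between $\frac12$ and $1$ on which $w$ has $W^{1,2}$ norm at most $C\eps^{1/2}$. We apply the Sobolev inequality on this sphere, with a loss of $|\log r|$ when $n=3$, and then \eqref{eq:hom}. It follows that the mean of $|w|$ over $B_r(z)$ is at most
$$\eps^{1/2-o(1)}r^{-(n-3)/2}\leq\eps^{\kappa/2-o(1)}m .$$
Since $|\rho|$ is subharmonic, we get $|\rho|\leq Cm$ on $B_{3r/4}(z)$, and so $|\nabla\rho|\leq Cm/r$ on $B_{r/2}(z)$. By interpolation, $|w|\leq\delta m$ on $B_{r/2}(z)$. Using \eqref{eq:hom} again,
\begin{equation}\label{eq:affine}
|t^{-d}\rho(tx)-l(x)|\leq3\delta m\qquad\text{for }x\in B_{r/2}(z).
\end{equation}

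\emph{Step 2: $e$ has small oscillation.} On $\{\rho>0\}$ put
$$h:=v_Q-v_1,\qquad g_i:=(v_{i+1}-v_i)/h,\qquad g:=(g_1,\dots,g_{Q-1}).$$
Then $h$ is a positive harmonic function comparable to $\rho$, and $\dv(h^2\nabla g_i)=0$. Also, $g$ and $e$ are bi-Lipschitz functions of one another. Define convex sets
$$K_1:=B_{r/2}(z)\cap\{l>4\delta m\},\quad K_2:=B_{2r/5}(z)\cap\{l>5\delta m\},\quad K_3:=B_{r/3}(z)\cap\{l>6\delta m\}.$$
The $c\delta r$-neighbourhood of $K_{k+1}$ lies in $K_k$, and $\rho\geq c\delta m$ on $tK_1$. Write $E(A):=\int_A\rho^2|\nabla e|^2$. Interior gradient estimates for $g$ give
\begin{equation}\label{eq:osc}
\big(\osc_{tK_{k+1}}g\big)^2\leq\delta^{-C}m^{-2}r^{2-n}E(tK_k),\qquad k=1,2 .
\end{equation}
There are at least $c/r$ disjoint balls of the form $tB_r(z)$. So $E(tK_1)\leq Cr\eps$ for some $t$, and for this $t$ the oscillation of $g$ on $tK_2$ is at most $\eps^{\kappa/2-o(1)}$. By \eqref{eq:hom}, changing $t$ changes $g(tx)$ by at most $C\sigma/(\delta m)\leq\eps^{1/2-o(1)}$. Hence on $K:=\bigcup_ttK_2$, each $g_i$ stays within $\tau:=\eps^{\kappa/2-o(1)}$ of a constant $b_i$.

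\emph{Step 3: the energy of $e$ on $K$ is small.} Let $\psi$ be the truncation of $g_i-b_i$ at $\pm2\tau$. Let $\chi_0\in C_c^\infty(B_4)$ be a non-negative radial function equal to $1$ on $B_3$. Test the equation for $g_i$ with $\chi_0\psi\min\{1,(h-\eta)_+/\eta\}$, and let $\eta\downarrow0$. The term in which the last factor is differentiated is bounded by $C\int_{\{\eta<h<2\eta\}}\chi_0|\nabla v|^2$, which tends to $0$. Since $|h^2x\cdot\nabla g_i|\leq C|v||\dot v|$, we obtain
$$\int_Kh^2|\nabla g_i|^2\leq\Big|\int\psi\,h^2\nabla g_i\cdot\nabla\chi_0\Big|\leq C\tau\sigma .$$
Therefore $E(K)\leq\eps^{1+\kappa/2-o(1)}$.

\emph{Step 4: the layer around $\{l=0\}$.} Fix $t$, and let $a$ be a value of $e$ on $tK_3$, or any unit vector if $K_3$ is empty. By \eqref{eq:osc}, on $tK_3$ we have
$$F_a^+\leq M_t:=\delta^{-C}m^{-1}r^{2-n}E(tK_2).$$
By \eqref{eq:affine}, the subharmonic function $(F_a^+-M_t)_+$ vanishes in $tB_{r/3}(z)$ outside the dilate of $\{|l|\leq6\delta m\}$. If this set meets the ball then $|\nabla l|\geq cm/r$, so it is a slab of width at most $C\delta r$. Applying the mean value inequality $c/\delta$ times, on balls of radius $C'\delta r$ with $C'$ large, gives
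$$F_a^+\leq M_t+Cm2^{-c/\delta}\qquad\text{on }tB_{r/4}(z).$$
The last term is smaller than any power of $\eps$. Consequently
$$m\,\Delta F_a^+\big(tB_{r/6}(z)\big)\leq\delta^{-C}E(tK_2)+\eps^{10}.$$
Steps 2--4 apply equally to $\{\rho<0\}$. Now use \eqref{eq:sandwich} and sum over an $(r/100)$-net of values of $t$. The balls $tB_{r/6}(z)$ cover $\mathcal T$, and the sets $tK_2$ have bounded overlap. The lemma follows from Step 3.
\end{proof}

For a sequence $a$ of numbers or vectors bounded by a power of $1/\eps$, define
$$\nu(a):=\lim\frac{\log|a|}{\log\eps}\in(-\infty,\infty].$$

\subsection{Frequency Two}

Let $d=2$. After a rotation, $q=\sum\lambda_ix_i^2$ with $|\lambda_1|$ maximal. Order the coordinates so that $\nu(\lambda_i)=0$ for $i\leq k$ and $\nu(\lambda_i)>0$ for $i>k$. Since $q_0$ is harmonic and non-zero, $k\geq2$. Let $P$ be the projection onto the first $k$ coordinates, let $\tau:=\sum_{i>k}\lambda_i$, and set
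$$\xi:=\sum_{i>k}\lambda_ix_i^2-\tau x_1^2,\qquad X:=\tfrac12Px+\frac{\tau}{2\lambda_1}x_1e_1 .$$
Then $\xi\in\HH_2$, $|\xi|\leq\eps^\gamma$ for some $\gamma>0$, and $\xi+\nabla q\cdot X=q$. It remains to verify the second condition in \eqref{eq:triple}.

Fix $\eta>0$, and let $\lambda_*:=\min_{i\leq k}|\lambda_i|=\eps^{o(1)}$. If $|z|=1$ and $|Pz|\geq\eta$, then $|\nabla q(z)|\geq2\eta\lambda_*$. So the ball $B_r(z)$ with $r=c\delta\eta\lambda_*$ is regular, and both $r$ and $m$ equal $\eps^{o(1)}$. The set
$$A_\eta:=\{\tfrac12\leq|x|\leq2,\ |Px|\geq\eta|x|\}$$
is covered by $\eps^{-o(1)}$ of the corresponding tubes. Lemma \ref{lem:tube} gives $|\Delta\rho|(A_\eta)=o(\eps)$.

Let $\phi$ be a fixed cut-off supported in $A_\eta$. By \eqref{eq:sandwich} and the Caccioppoli inequality for $w$,
$$\int\phi^2\tr S\leq C\|w\|^2+C|\Delta\rho|(A_\eta)=o(\eps).$$
As $\eta$ is arbitrary, $\int|Px||\nabla\chi|\tr S=o(\eps)$. Applying \eqref{eq:virial} to $\chi X$ now gives
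$$2\ell(\chi\nabla q\cdot X)=\int\chi\Big(\frac k2\tr S-S:P\Big)+o(\eps)\geq-o(\eps),$$
because $S:P\leq\tr S$ and $k\geq2$. This contradicts Lemma \ref{lem:triple} with $\lambda=1$, and proves Theorem \ref{thm:loj} for $d=2$.

\subsection{Dimension Three}

Let $n=3$. The size condition in Lemma \ref{lem:tube} now reads $m^2\geq\eps^{1-\kappa}$.

\emph{Step 1: finitely many centres.} We claim that there are points $z_1,\dots,z_N\in S^2$, with $N\geq1$ independent of $j$, such that for all $z\in S^2$,
\begin{equation}\label{eq:star}
M(z):=\sup_{B_{4s}(z)}|q|\leq C\big(|q(z)|+s|\nabla q(z)|\big),\qquad s=s(z):=\min_i|z-z_i| .
\end{equation}
Away from the finitely many zeros of $\nabla q_0$ on $S^2$, this holds for any choice of points. Let $z_*$ be one of these zeros, and choose $Y\in\HH_d$ with $Y(z_*)>0$. In a conformal coordinate $\zeta$ near $z_*$, the function $U:=q/Y$ solves $\dv(Y^2\nabla U)=0$. So $f:=\del_\zeta U$ satisfies $|\del_{\bar\zeta}f|\leq C|f|$.

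By the similarity principle \cite{Vek62}, $f$ is a holomorphic function times $e^\omega$, with $\omega$ uniformly bounded. The limit of $f$ is not identically zero, since $q_0(z_*)=0$ and $q_0\not\equiv0$. By Hurwitz's theorem, on a fixed smaller disc $|f|$ is comparable to $\prod_k|\zeta-\zeta_k|$, with boundedly many factors.

Include $z_*$ and the points $\zeta_k$ among the centres. For $z$ near $z_*$ we then have $|\nabla U|\leq C|\nabla U(z)|$ on $S^2\cap B_{s/2}(z)$. This bounds $|q|$ on that cap by the right side of \eqref{eq:star}. Since $q$ is a homogeneous polynomial of degree $d$, \eqref{eq:star} follows.

By \eqref{eq:star} and Taylor's theorem, for a small constant $c$,
\begin{equation}\label{eq:reg}
B_{c\delta s}(z)\text{ is regular, with }m\geq c'\delta M(z),\qquad\text{whenever }c\delta s\geq\eps^2 .
\end{equation}

\emph{Step 2: the necks.} Write $q(z_i+\zeta)=\sum_\alpha a_{i\alpha}\zeta^\alpha$ for $\zeta\in\R^3$, and set
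$$\Lambda_i(t):=\min_\alpha\big(\nu(a_{i\alpha})+|\alpha|t\big).$$
Then $\Lambda_i(0)=0$, and for $t\in[0,1]$ the supremum of $|q|$ on $B_{\eps^t}(z_i)$ is $\eps^{\Lambda_i(t)+o(1)}$.

Call $z_i$ \emph{active} if $\nu(q(z_i))\geq\frac12$. In this case let $t_i\in(0,\frac12]$ be the least $t$ with $\Lambda_i(t)=\frac12$. On $[0,t_i)$ the minimum is attained with $|\alpha|\geq1$, so $\Lambda_i$ has slope at least $1$ there. If $z_i$ is inactive, put $t_i:=1$.

If $\nu(z_i-z_k)\geq t_i$, then $\Lambda_i=\Lambda_k$ on $[0,t_i]$, and hence $t_i=t_k$. This condition is therefore an equivalence relation. We keep one centre from each class, and from now on $s$ is the distance to the remaining centres. Choose $\kappa>0$ so small that
$$t_i>4\kappa,\qquad\nu(z_i-z_k)<t_i-4\kappa\ \ (k\neq i),\qquad\nu(q(z_i))<\tfrac12-\kappa\ \ (z_i\text{ inactive}).$$
We will decrease $\kappa$ once more in Step 5. Let
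$$\Delta_i:=S^2\cap B_{\eps^{t_i-\kappa}}(z_i).$$
Outside these discs, discarding centres has changed $s$ only by a factor $1+o(1)$. So \eqref{eq:reg} still holds there, and moreover $M(z)\geq\eps^{1/2-\kappa+o(1)}$. If $z_i$ is inactive, the ball $B_{8\eps^{1-\kappa}}(z_i)$ is itself regular, since $q$ is nearly constant on it, and it has $m\geq\eps^{1/2-\kappa}$.

Thus the part of $\operatorname{spt}\chi$ lying outside the cones over the active discs is covered by $O(\delta^{-2}|\log\eps|)=\eps^{-o(1)}$ tubes to which Lemma \ref{lem:tube} applies.

\emph{Step 3: a derivation.} Let $\mathbb K$ be the ring of real sequences bounded by a power of $1/\eps$, modulo those with $\nu=\infty$. This is Robinson's asymptotic field, and $\nu$ is a valuation on it with value group $\R$. Its residue field $\mathbb F$ contains $\R$. As a valued field, $\mathbb K$ is isomorphic to the Hahn series field $\mathbb F((\mathsf t^\R))$, by an isomorphism inducing the identity on $\mathbb F$ (\cite{TW04}; cf.~\cite{Kap42}). The operator $\mathsf t\,d/d\mathsf t$ therefore gives a derivation $a\mapsto a'$ of $\mathbb K$ with
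\begin{equation}\label{eq:der}
\nu\big(a'-\nu(a)a\big)>\nu(a)\qquad\text{for all }a\neq0 .
\end{equation}
In particular $\nu(a')>0$ whenever $a$ is bounded.

Fix a basis of $\HH_d$ consisting of polynomials with rational coefficients. Apply the derivation to the coordinates of $q$ in this basis and to the coordinates of the $z_i$, and choose representatives. We obtain $\xi\in\HH_d$ and $z_i'\in\R^3$ with
$$|\xi|+|z_i'|\leq\eps^\gamma\qquad\text{for some }\gamma>0 .$$
By the Leibniz rule,
\begin{equation}\label{eq:taylor}
(\xi+\nabla q\cdot z_i')(z_i+\zeta)=\sum_\alpha a_{i\alpha}'\zeta^\alpha,
\end{equation}
where $a_{i\alpha}'$ represents the derivative of $a_{i\alpha}$. By \eqref{eq:der}, $|a_{i\alpha}'|\leq C|a_{i\alpha}|+\eps^{10}$. Applying \eqref{eq:der} to each coordinate of $z_i-z_k$ gives
\begin{equation}\label{eq:pair}
z_i'-z_k'=\frac{\log|z_i-z_k|}{\log\eps}\,(z_i-z_k)+o(|z_i-z_k|).
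\end{equation}

\emph{Step 4: the vector field.} Let $\psi_i(t)$ equal $t$ for $t\leq t_i-3\kappa$, equal $t_i$ for $t\geq t_i-2\kappa$, and be affine in between. For $z\in S^2$ put
$$\theta_i(z):=\psi_i\Big(\frac{\log|z-z_i|}{\log\eps}\Big),\qquad X_i(z):=z_i'+\theta_i(z)(z-z_i).$$
Then $|X_i|=o(1)$ and $|z-z_i||\nabla\theta_i|=o(1)$, uniformly on $S^2$. Take a partition of unity $(\eta_i)$ with $\eta_i=0$ where $|z-z_i|\geq2s$, and with $|\nabla\eta_i|\leq C/s$. Let $X:=\sum\eta_iX_i$, extended to $\R^3$ with homogeneity one.

Suppose $\eta_i\eta_k\neq0$ at $z$, with $i\neq k$. Then $|z_i-z_k|\leq4s$, so both $\theta_i(z)$ and $\theta_k(z)$ equal $\log s/\log\eps+o(1)$. By \eqref{eq:pair},
$$X_i-X_k=\frac{\log(|z_i-z_k|/s)}{\log\eps}\,(z_i-z_k)+o(s)=o(s).$$
Hence $\nabla X=\theta P+o(1)$, where $P$ is the projection onto $x^\perp$ and $\theta:=\sum\eta_i\theta_i\geq-o(1)$. Since $P$ has rank two, \eqref{eq:virial} gives
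$$2\ell(\chi\nabla q\cdot X)=\int2\chi\theta\,(\tr S-S:P)+o(\eps)\geq-o(\eps).$$

\emph{Step 5: the remainder.} Let $R:=\xi+\nabla q\cdot X-\frac12q$, which is homogeneous of degree $d$. By \eqref{eq:taylor}, on $S^2$ we have $R=\sum\eta_iR_i$, where
$$R_i(z_i+\zeta)=\sum_\alpha\Big(a_{i\alpha}'+\big(\theta_i|\alpha|-\tfrac12\big)a_{i\alpha}\Big)\zeta^\alpha .$$
Thus $|R(z)|\leq CM(z)+C\eps^{10}$. In particular $|R|\leq C\delta^{-1}m$ on each of the tubes in Step 2.

Let $\phi$ be a cut-off, homogeneous of degree zero, which equals $1$ on the active discs and vanishes outside their doubles, with the natural gradient bound. By Lemma \ref{lem:tube},
\begin{equation}\label{eq:out}
|\ell(\chi(1-\phi)R)|\leq\int\chi(1-\phi)|R|\,d|\Delta\rho|\leq\eps^{1+\kappa/2-o(1)} .
\end{equation}

On the double of an active disc $\Delta_i$ we have $\eta_i=1$ and $\theta_i=t_i$. So there $R=\sum b_\alpha\zeta^\alpha$, with
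$$b_\alpha:=a_{i\alpha}'+\big(t_i|\alpha|-\tfrac12\big)a_{i\alpha}.$$
We always have $\nu(b_\alpha)\geq\nu(a_{i\alpha})$, and $\nu(a_{i\alpha})+|\alpha|t_i\geq\frac12$. If equality holds in the latter, then $b_\alpha=a_{i\alpha}'-\nu(a_{i\alpha})a_{i\alpha}$, and \eqref{eq:der} gives $\nu(b_\alpha)>\nu(a_{i\alpha})$. Hence there is $\gamma'>0$, independent of $\kappa$, such that
$$\nu(b_\alpha)+|\alpha|t_i\geq\tfrac12+2\gamma'\qquad\text{for all }\alpha\text{ and all active }z_i .$$
We require $d\kappa<\gamma'$. On the doubled disc we then have
$$|R|+\eps^{t_i-\kappa}|\nabla R|\leq\eps^{1/2+\gamma'}.$$
As the disc is two-dimensional, $\|\nabla(\chi\phi R)\|_{L^2}\leq C\eps^{1/2+\gamma'}$. By \eqref{eq:summary},
$$|\ell(\chi\phi R)|\leq\|\nabla w\|_{L^2(B_3)}\,\|\nabla(\chi\phi R)\|_{L^2}\leq C\eps^{1+\gamma'} .$$
Together with \eqref{eq:out}, this gives $\ell(\chi R)=o(\eps)$. So \eqref{eq:triple} holds with $\lambda=\frac12$, which contradicts Lemma \ref{lem:triple}. The proof of Theorem \ref{thm:loj} is complete. \qed

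\section{Proof of Uniqueness}\label{sec:unique}

We return to $T$. Let $u^r:=u(r\,\cdot)/\|u\|_r$, viewed as a map into $\R\times\X$. By (A) and (B), these maps are uniformly Lipschitz on $B_2$ for small $r$.

\begin{lemma}\label{lem:approx}
For small $r$ there is a harmonic map $h:B_2\to\R\times\X$ with
$$\|\dist(u^r,h)\|_{L^2(B_2)}\leq C\|u\|_r/r .$$
\end{lemma}

\begin{proof}
Let $\tilde h$ be the harmonic map on $B_{2r}$ with the same trace as $u$. If $\tilde u$ is Lipschitz and has this trace, then by (A) its graph is a competitor for $T$. Since $1+\frac t2-\frac{t^2}8\leq\sqrt{1+t}\leq1+\frac t2$ for $t\geq0$,
$$\int_{B_{2r}}|\nabla u|^2\leq\int_{B_{2r}}|\nabla\tilde u|^2+\frac14\int_{B_{2r}}|\nabla u|^4 .$$
Take $\tilde u$ to equal $\tilde h$ outside a thin boundary layer, and to interpolate geodesically to $u$ within it. As the layer shrinks, Hardy's inequality for $\dist(u,\tilde h)\in W^{1,2}_0$ shows that the energy of $\tilde u$ tends to that of $\tilde h$. By \eqref{eq:convex},
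$$\int_{B_{2r}}|\nabla\dist(u,\tilde h)|^2\leq\frac12\int_{B_{2r}}|\nabla u|^4 .$$
On $B_{2r}$ we have $|\nabla u|\leq C\|u\|_r/r$. Rescaling and applying the Poincar\'e inequality proves the lemma.
\end{proof}

By (B), $\|u\|_r=r^{d+o(1)}$ with $d>1$. So Lemma \ref{lem:approx} shows that tangent maps are harmonic, and (C) confirms that $d$ is an integer. In particular, the error in Lemma \ref{lem:approx} is at most $Cr^{1/2}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $k$, let $h$ be given by Lemma \ref{lem:approx} with $r=2^{-k}$. The real component $\bar h$ of $h$ is a harmonic function. Expanding it in homogeneous harmonic polynomials gives $|\int_{B_1}\bar h\dot{\bar h}|\leq\int_{B_1}|\dot{\bar h}|^2$. Applying Theorem \ref{thm:loj} to the other component, we obtain
\begin{equation}\label{eq:lojh}
\Big|\int_{B_1}h\cdot\dot h\Big|\leq C\|\dot h\|_{L^2(B_1)}^{1+\gamma}.
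\end{equation}

Let $H(t):=t^{-n-2d}\int_{B_t}|h|^2$. By \eqref{eq:weiss}, which holds for both components,
$$t\del_tH=2t^{-n-2d}\int_{B_t}h\cdot\dot h,\qquad(t\del_t)^2H=4t^{-n-2d}\int_{B_t}|\dot h|^2 .$$
So $H$ is convex in $\log t$. Define $\sigma_k\geq0$ by $\sigma_k^2:=H(2)-2H(1)+H(\frac12)$. Then
\begin{equation}\label{eq:sigma}
\|\dot h\|_{L^2(B_1)}\leq C\sigma_k .
\end{equation}
By convexity, both $H(2)-H(1)$ and $H(1)-H(\frac12)$ lie within $\sigma_k^2$ of $H'(1)\log2$. By \eqref{eq:lojh}, both are therefore $O(\sigma_k^{1+\gamma})$.

Now set
$$A_k:=2^{2dk}\|u\|_{2^{-k}}^2,\qquad\omega_k:=A_{k-1}/A_k-1 .$$
By (B), $\omega_k\to0$. By Lemma \ref{lem:approx}, $H(2^i)=A_{k-i}/A_k+O(2^{-k/2})$ for $i=-1,0,1$. Hence $\sigma_k\to0$, and
$$|\omega_k|+|\omega_{k+1}|\leq C\sigma_k^{1+\gamma}+C2^{-k/2},\qquad\sigma_k^2=\omega_k-\omega_{k+1}+O\big(\omega_{k+1}^2+2^{-k/2}\big).$$
The first estimate allows us to absorb the term $\omega_{k+1}^2$ in the second. Put $\tilde\omega_k:=\omega_k+C_12^{-k/2}$ with $C_1$ large, and $\tilde\sigma_k:=\sigma_k+2^{-k/4}$. For large $k$,
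$$\tilde\omega_k-\tilde\omega_{k+1}\geq c\,\tilde\sigma_k^2,\qquad\tilde\omega_k\leq C\tilde\sigma_k^{1+\gamma}.$$
Thus $\tilde\omega_k$ decreases to $0$, and $\tilde\omega_k-\tilde\omega_{k+1}\geq c\,\tilde\omega_k^{2/(1+\gamma)}$. It follows that
$$\tilde\omega_k\leq Ck^{-(1+\gamma)/(1-\gamma)} .$$
By concavity we also have $\tilde\omega_k^{\gamma/(1+\gamma)}-\tilde\omega_{k+1}^{\gamma/(1+\gamma)}\geq c\,\tilde\sigma_k$. Summing,
\begin{equation}\label{eq:sum}
\sum_{i\geq k}\tilde\sigma_i\leq Ck^{-\gamma/(1-\gamma)} .
\end{equation}
Since $\sum|\omega_k|<\infty$, the sequence $A_k$ has a finite positive limit.

Let $U_r:=r^{-d}u(r\,\cdot)$. By \eqref{eq:sigma}, Lemma \ref{lem:approx} and the $L^2$ estimate in \eqref{eq:hom},
$$\|\dist(U_r,U_{2^{-k}})\|_{L^2(B_1)}\leq C\tilde\sigma_k\qquad\text{for }2^{-k-1}\leq r\leq2^{-k}.$$
By \eqref{eq:sum}, $U_r$ converges in $L^2(B_1)$ at the rate $|\log r|^{-\gamma/(1-\gamma)}$. The maps $U_r$ are uniformly Lipschitz, so they converge uniformly at a rate $|\log r|^{-\beta}$ with $\beta>0$. The limit is non-zero, homogeneous and harmonic. By (C) it has the form appearing in \eqref{eq:expansion}.
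\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:second}]
If $d=2$, apply Theorem \ref{thm:main}. If $d\geq3$, then (A) and (B) give $|u(x)|\leq C|x|^{5/2}$, so the limit is zero.
\end{proof}

\section{Open Questions}\label{sec:open}

The first question is the case left open by Theorem \ref{thm:main}.

\textbf{Question 1:} Does Theorem \ref{thm:loj} hold when $n\geq4$ and $d\geq3$?

A positive answer would give uniqueness at every flat singular point, since Section \ref{sec:unique} uses nothing else about $n$ and $d$. Sections \ref{sec:id}--\ref{sec:tubes} and the derivation \eqref{eq:der} are available in general. What is missing is the vector field $X$. For $n\geq4$ the necks can lie along singular sets of positive dimension in $S^{n-1}$, and finitely many centres no longer suffice.

\textbf{Question 2:} Can the convergence in \eqref{eq:expansion} be slower than every power of $|x|$?

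We expect that it can, when a neck between nodal domains with different vectors $c(\Omega)$ stays open at all scales. We have not constructed such an example.

\textbf{Question 3:} Does Lemma \ref{lem:approx} hold for the alternating stable varifolds of \cite{MS26}?

The minimising property enters our argument only through this lemma. Any error bounded by a positive power of $r$ would be enough to extend Theorem \ref{thm:main} to that class.

\end{document}
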